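\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title[Second order asymptotics of Fekete determinants]{Second order asymptotics of Fekete determinants and the Mabuchi functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the term of order $N$ in the logarithm of the maximal Vandermonde determinant of $N$ points on a polarized manifold of any dimension, and in the free energy of the associated gas at every temperature. For $C^{1,1}$ weights it is given by the Mabuchi functional and the entropy of the equilibrium potential. For Gram determinants no regularity is needed: in particular, Donaldson's quantization of the Mabuchi functional converges at every potential of finite energy. Fujita approximation gives a relative form of the expansion for big line bundles.
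\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be an ample line bundle on a connected complex projective manifold $X$ of dimension $n$, with a metric $h$ whose curvature is a K\"ahler form $\omega$. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\omega_u=\omega+dd^cu$, $V=\int_X\omega^n$, $\MA(u)=V^{-1}\omega_u^n$ and $\mu_0=\MA(0)$. Given an $L^2(\mu_0)$-orthonormal basis $s_1,\dots,s_N$ of $H^0(X,kL)$, $N=N_k$, and a continuous weight $\phi$, set
\begin{equation}\label{eq:D}
D_k(x_1,\dots,x_N):=|\det(s_i(x_j))|_h^2\,e^{-k(\phi(x_1)+\dots+\phi(x_N))}.
\end{equation}
The maximum points of $D_k$ are the \emph{Fekete configurations}. The integral $\int_{X^N}D_k^b\,d\mu_0^{\otimes N}$ is the partition function of a gas at inverse temperature $2b$, which is the Coulomb gas when $n=1$.

The leading behaviour of these quantities is governed by the envelope $u=P_\omega(\phi)$, the largest $\omega$-psh function below $\phi$, and by the Monge--Amp\`ere energy $E$. After Zaharjuta's work on the transfinite diameter \cite{Zah75}, Berman and Boucksom \cite{BB10} (see also \cite{Ber14}) proved that
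\begin{equation}\label{eq:first}
N^{-1}\log\|D_k\|_{L^b}=-kE(u)+o(k).
\end{equation}
This led to the equidistribution of Fekete points \cite{BBW11}. Power-saving error terms were obtained in \cite{DMN17}.

The problem we consider is to continue \eqref{eq:first} up to $o(1)$. When $n=1$ the answer was predicted by Zabrodin and Wiegmann \cite{ZW06}. Under regularity assumptions on the equilibrium measure, it was proved for $b=\infty$ by Sandier--Serfaty \cite{SS15} and B\'etermin--Sandier \cite{BS18}, and for $b<\infty$ by Lebl\'e--Serfaty \cite{LS17}, with refinements in \cite{BBNY19,AS21}. These proofs use that $\log D_k$ is a sum of pair interactions, which fails for $n\geq2$. In higher dimension, the only general result we know concerns $b=1$ and smooth weights with $\omega_\phi>0$. There the Bergman kernel expansion applies and produces the Mabuchi functional $\cM$ \cite{Don05,Bern09b,Kle14}.

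In this paper we solve the problem in every dimension and at every temperature. We assume nothing on the sign of $\omega_\phi$ or on the shape of the contact set $\{u=\phi\}$. The functionals are defined in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
For $b\in(0,\infty]$ there is a real constant $c(n,b)$, depending only on $n$ and $b$, such that for every $\phi\in C^{1,1}(X)$, with $u=P_\omega(\phi)$,
$$
\frac1N\log\|D_k\|_{L^b}=-kE(u)+\log N+c(n,b)+\frac12\cM(u)-\frac1b\Ent(u)+o(1).
$$
\end{theorem}

The proof has a global part, which is the case $b=1$, and a local part, which compares the other exponents with it. Each holds in greater generality.

For the global part, fix a line bundle $F$ with a smooth metric of curvature $\Theta$, and put $\gamma:=\Theta+\Ric(\omega)$. A Borel function $w$ defines the Hermitian form $H_k(w)(s)=\int_X|s|^2e^{-w}d\mu_0$ on $H^0(X,kL+F)$, whose dimension we again call $N$. We set
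$$
\Lambda_k(w):=-\frac1N\log\frac{\det H_k(w)}{\det H_k(0)},\qquad \beta_k(w):=\frac1N\sum_i|s_i|^2e^{-w}\mu_0,
$$
where $(s_i)$ is $H_k(w)$-orthonormal; $\Lambda_k(w)=+\infty$ if $H_k(w)=0$. We call an $\omega$-psh function $u$ an \emph{equilibrium potential} of a Borel function $\phi:X\to[-\infty,+\infty]$ if
$$
\phi\geq u\quad\mu_0\text{-a.e.},\qquad\phi=u\quad\MA(u)\text{-a.e.}
$$
Every $u$ in the finite energy class $\cE^1$ is an equilibrium potential of itself. If $\phi:X\to(-\infty,+\infty]$ is lower semicontinuous and finite on a non-pluripolar set, its regularized envelope $P_\omega(\phi)$ is a bounded equilibrium potential.

\begin{theorem}\label{thm:gram}
Let $u\in\cE^1$ be an equilibrium potential of $\phi$ and let $w$ be a bounded Borel function. Then, in $(-\infty,+\infty]$,
$$
\lim_{k\to\infty}\big(\Lambda_k(k\phi+w)-kE(u)\big)=\frac12\cM(u)+J_\gamma(u)+\int_Xw\,\MA(u).
$$
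If $\Ent(u)<+\infty$, then $\Ent\big(\MA(u)\,|\,\beta_k(k\phi+w)\big)\to0$. In particular $\beta_k(k\phi+w)\to\MA(u)$ in total variation.
\end{theorem}

On $\cE^1$, the first order statement $k^{-1}\Lambda_k(ku)\to E(u)$ goes back to \cite{BF14,DLR20}. The choice $F=K_X$, with the metric induced by $\mu_0$, gives $\gamma=0$ and hence:

\begin{corollary}
For $F=K_X$ and every $u\in\cE^1$ we have $2(\Lambda_k(ku)-kE(u))\to\cM(u)$. This sequence is bounded if and only if $u$ has finite entropy.
\end{corollary}

The local part works for big line bundles. In that case $h$ is any smooth metric, with curvature $\theta$, and $\mu_0$ is any smooth probability volume form. We take $F$ trivial, $V={\rm vol}(L)$ and $\MA(u)=V^{-1}\theta_u^n$, with the non-pluripolar product.

\begin{theorem}\label{thm:big}
Let $L$ be big.
\begin{itemize}
\item[(i)] If $\phi$ has a $\theta$-psh equilibrium potential $u$ with minimal singularities and finite entropy, then $\beta_k(k\phi)\to\MA(u)$ in total variation.
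\item[(ii)] If $\phi\in C^{1,1}(X)$, $u=P_\theta(\phi)$, and the basis in \eqref{eq:D} is $H_k(k\phi)$-orthonormal, then
$$
\frac1N\log\|D_k\|_{L^b}=\log N+c(n,b)+\Big(1-\frac1b\Big)\Ent(u)+o(1).
$$
\end{itemize}
\end{theorem}

For $C^{1,1}$ weights, (i) is due to Berman \cite{Ber09,Ber18}; see also \cite{BB17}.

\smallskip
Our method is related to the work of Di Nezza, Trapani and Trusiani on the Mabuchi functional in big classes \cite{DTT24}. They exhaust a class by smaller ones and project a given potential to each of them, which only cuts its Monge--Amp\`ere measure down on a contact set. A convexity inequality then passes to the limit by semicontinuity of the entropy. We use their projection with Fujita approximations to reach big bundles. A similar projection and a convex functional, attached to the smaller class $(k-c)L$, bound $\Lambda_k$ from below. The bound from above comes from a second convex functional, attached to the larger class $(k+c)L$. Up to energy terms, each of the two functionals is asymptotically at least $\frac12\cM$, while their sum is at most $\cM$.

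The two functionals are variants of those of Berndtsson \cite{Bern09b} and Donaldson \cite{Don05}. Using their convexity at a metric of constant scalar curvature (cscK) is an idea of these papers and of \cite{CS12}, and perturbing $\cM$ by $J_\chi$ is a device of \cite{BB17,BDL17}. The twisted cscK metrics we need come from Chen--Cheng \cite{CC21}. Darvas and Zhang \cite{DZ26} obtain the entropy as a second order term for a different approximation, by Aubin--Yau equations.

We do not prove Theorem \ref{thm:gram} for big $L$, and we do not compute $c(n,b)$, apart from the evident value $c(n,1)=-1$.

\section{Preliminaries}\label{sec:prelim}

The bundle $L$ is ample until the end of Section \ref{sec:quant}, and $\cH$ is the space of smooth $\psi$ with $\omega_\psi>0$.

\subsection{Energies and entropy}
For probability measures, $\Ent(\mu|\nu):=\int\log(d\mu/d\nu)\,d\mu$ if $\mu\ll\nu$, and $+\infty$ otherwise. Pinsker's inequality says that $\|\mu-\nu\|^2\leq2\Ent(\mu|\nu)$. For $u\in\cE^1$ and a smooth closed real $(1,1)$-form $\chi$, put $\Ent(u):=\Ent(\MA(u)|\mu_0)$, $\bar\chi:=\frac nV\int_X\chi\wedge\omega^{n-1}$ and
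\begin{gather*}
E(u):=\frac1{(n+1)V}\sum_{j=0}^n\int_Xu\,\omega_u^j\wedge\omega^{n-j},\qquad E_\chi(u):=\frac1V\sum_{j=0}^{n-1}\int_Xu\,\chi\wedge\omega_u^j\wedge\omega^{n-1-j},\\
J_\chi:=E_\chi-\bar\chi E,\qquad\cM:=\Ent-J_{\Ric(\omega)},\qquad\cF_\chi:=\tfrac12\cM+J_\chi.
\end{gather*}
The last three functionals are unchanged by adding constants to $u$. At $\psi\in\cH$ the differentials of $E$, $J_\chi$ and $\cF_\chi$ are the measures
$$
\MA(\psi),\qquad J'_\chi(\psi):=\frac nV\chi\wedge\omega_\psi^{n-1}-\bar\chi\,\MA(\psi),\qquad J'_{\chi-\frac12\Ric(\omega_\psi)}(\psi).
$$
We also set
$$
\delta(u,v):=E(u)-E(v)+\int_X(v-u)\MA(u)\geq0.
$$
Then $J_\omega(u)=\delta(u,0)$. For smooth $v$, integration by parts gives
\begin{equation}\label{eq:J}
J_{dd^cv}(u)=\int_Xv\,(\MA(u)-\mu_0),\qquad J_{\omega_v}(u)=\delta(u,v)+{\rm const}\quad(v\in\cH).
\end{equation}
We use the following facts from \cite{BBEGZ19,Dar15,BDL17}, where $d_1$ is the Darvas distance.
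\begin{itemize}
\item[(E1)] $E$ and $J_\chi$ are $d_1$-continuous and $\Ent$ is $d_1$-lower semicontinuous. Each $u\in\cE^1$ is a decreasing $d_1$-limit of elements of $\cH$, and $e^{-au}\in L^1$ for all $a>0$. If $v\leq u$, then $d_1(u,v)=E(u)-E(v)$.
\item[(E2)] Up to factors depending only on $n$, $\delta$ is symmetric and satisfies the triangle inequality. If $\delta(u_j,u)\to0$, then $u_j-\sup u_j\to u-\sup u$ for $d_1$.
\item[(E3)] $|J_\chi|\leq C_\chi(1+J_\omega)$, and $d_1(0,\cdot)\leq C(1+J_\omega)$ on $\{E=0\}$.
\end{itemize}

\begin{theorem}[Chen--Cheng \cite{CC21}]\label{thm:CC}
Let $\chi\geq0$ be smooth and closed. If $\cM+J_\chi$ is bounded below and $d_1$-proper on $\cH\cap\{E=0\}$, then it has a critical point in $\cH$.
\end{theorem}

\subsection{Envelopes and geodesics}
If $\phi$ is continuous, $\MA(P_\omega(\phi))$ is carried by $\{P_\omega(\phi)=\phi\}$. If $v\leq u$ are bounded and $\omega$-psh, Demailly's inequality gives $\mathbf1_{\{v=u\}}\MA(v)\leq\MA(u)$. In a big class, if $u_1,u_2$ and $v=P_\theta(\min(u_1,u_2))$ are $\theta$-psh, then by \cite[Lemma 3.7]{DDL18}
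\begin{equation}\label{eq:roof}
\theta_v^n\leq\mathbf1_{\{v=u_1\}}\theta_{u_1}^n+\mathbf1_{\{v=u_2\}}\theta_{u_2}^n.
\end{equation}

A path $(v_t)$ is a subgeodesic if $(x,z)\mapsto v_{{\rm Re}\,z}(x)$ is $\omega$-psh. Along bounded subgeodesics $E$ is convex, and so is $E_\chi$ when $\chi\geq0$ \cite{BB17}. Any $\psi,v\in\cH$ are joined by a subgeodesic of class $C^1$ on $X\times[0,1]$, the geodesic, along which $E$ is affine \cite{Ch00}. It satisfies $d_1(\psi,v)=\int_X|\dot v_0|\MA(\psi)$ \cite{Dar15}.

\subsection{Bergman measures}
The functional $\Lambda_k$ is increasing and concave, it commutes with adding constants, and its differential at $w$ is the probability measure $\beta_k(w)$.

\begin{lemma}\label{lem:smooth}
For $\psi\in\cH$ and $a\in\R$,
\begin{align}
\beta_k((k+a)\psi)&=\MA(\psi)+k^{-1}J'_{\gamma-a\omega-\frac12\Ric(\omega_\psi)}(\psi)+O(k^{-2})\quad\text{in }C^2,\label{eq:berg}\\
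\Lambda_k((k+a)\psi)&=(k+a)E(\psi)+\cF_{\gamma-a\omega}(\psi)+O(k^{-1}).\label{eq:smooth}
\end{align}
\end{lemma}

\begin{proof}
Regard $H_k((k+a)\psi)$ as the $L^2$ product defined by $he^{-\psi}$, the volume form $\MA(\psi)$, and a metric on $F$ of curvature $\Theta'=\gamma+a(\omega_\psi-\omega)-\Ric(\omega_\psi)$. The Bergman kernel expansion \cite[Section 4.1]{MM07} reads
$$
n!\,N\beta_k=k^n\omega_\psi^n+nk^{n-1}\big(\Theta'+\tfrac12\Ric(\omega_\psi)\big)\wedge\omega_\psi^{n-1}+O(k^{n-2})
$$
in $C^\infty$, uniformly in smooth compact families. Dividing by the total mass and using $J'_{\omega_\psi}(\psi)=0$ gives \eqref{eq:berg}. Integration along $t\psi$, $0\leq t\leq1$, gives \eqref{eq:smooth}.
\end{proof}

\section{Quantization of the Mabuchi functional}\label{sec:quant}

Fix $c>0$ such that $\alpha_-:=c\omega+\gamma$ and $\alpha_+:=c\omega-\Theta$ are K\"ahler forms, and put $k_\pm:=k\pm c$. Throughout, $k$ is large.

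\subsection{From finite energy potentials to twisted cscK metrics}
The next statement lets us test $\cM$ at a singular potential using only smooth critical points.

\begin{prop}\label{prop:anchor}
Let $\alpha$ be a K\"ahler form, $u\in\cE^1$, and let $m<\cF_\alpha(u)$ be a real number. There are a K\"ahler form $\chi$ and a critical point $\psi\in\cH$ of $\cF_{\alpha+\chi}$ such that
$$
\cF_{\alpha+\chi}(\psi)>m+J_\chi(u).
$$
\end{prop}

\begin{proof}
Take $v_j\in\cH$ decreasing to $u$. By monotone convergence $\delta(u,v_j)\to0$, and after extraction $j\delta(u,v_j)\to0$. Put $\chi_j=j\omega_{v_j}$. By \eqref{eq:J} and (E3), $\cF_{\alpha+\chi_j}\geq(j-C)J_\omega-C_j$. For large $j$, Theorem \ref{thm:CC} therefore gives a critical point $\psi_j\in\cH$ of $\cF_{\alpha+\chi_j}$.

Suppose that no pair $(\chi_j,\psi_j)$ works. By \eqref{eq:J},
$$
\cF_\alpha(\psi_j)+j\delta(\psi_j,v_j)\leq m+j\delta(u,v_j)=m+o(1).
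$$
Since $\delta(v_j,0)$ is bounded, (E2) and (E3) give $\cF_\alpha(\psi_j)\geq-C(1+\delta(\psi_j,v_j))$. Hence $\delta(\psi_j,v_j)\to0$, and $\psi_j\to u$ for $d_1$ up to constants. Lower semicontinuity gives $\cF_\alpha(u)\leq m$, a contradiction.
\end{proof}

\subsection{Approximation by a smaller class}

\begin{lemma}\label{lem:inner}
Let $\chi\geq0$ and let $\psi\in\cH$ be a critical point of $\cF_{\alpha_-+\chi}$. There is $C$ such that for all large $k$ and all $v\in\cE^1$,
$$
\Lambda_k(k_-v)-k_-E(v)+J_\chi(v)\geq\cF_{\alpha_-+\chi}(\psi)-Ck^{-1}(1+d_1(\psi,v)).
$$
\end{lemma}

\begin{proof}
By (E1) and dominated convergence we may assume $v\in\cH$. Let $(v_t)$ be the geodesic from $\psi$ to $v$, and let $g(t)$ be the left-hand side at $v_t$.

Write $kL+F=K_X+(kL+F-K_X)$. Then $H_k(k_-v_t)$ is the canonical $L^2$ product for a metric on the second summand. The curvature of this metric in the variables $(x,z)$ is $k_-(\omega+dd^cv_{{\rm Re}\,z})+\alpha_-\geq0$. By Berndtsson's theorem \cite{Bern09a} (see \cite{BP08} for non-smooth weights), the $L^2$ products form a semipositively curved bundle, so $\Lambda_k(k_-v_t)$ is convex in $t$. As $E$ is affine and $E_\chi$ is convex, $g$ is convex.

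By \eqref{eq:smooth} with $a=-c$, $g(0)=\cF_{\alpha_-+\chi}(\psi)+O(k^{-1})$. Since $(v_t-\psi)/t\to\dot v_0$ uniformly,
$$
g'(0)=\int_X\dot v_0\,\Big(k_-\big(\beta_k(k_-\psi)-\MA(\psi)\big)+J'_\chi(\psi)\Big).
$$
By \eqref{eq:berg} and the critical point equation, the measure in parentheses is $O(k^{-1})\MA(\psi)$. Thus $|g'(0)|\leq Ck^{-1}d_1(\psi,v)$, and $g(1)\geq g(0)+g'(0)$ is the claim.
\end{proof}

We next project $ku$ to the class $k_-L$. As in \cite[Section 4.3]{DTT24}, the loss is controlled on the contact set.

\begin{lemma}\label{lem:contact}
Let $u\in\cE^1$ with $\sup u<0$, and let $\tau>1$. There is $v\in\cE^1$ with $v\leq\tau u$ and
$$
E(v)\geq E(u)+(\tau-1)\tau^n\int_Xu\,\MA(u).
$$
\end{lemma}

\begin{proof}
Assume first $u\in\cH$, and let $v=P_\omega(\tau u)$. The function $v/\tau$ is $\omega$-psh, lies below $u$, and equals $u$ almost everywhere for $\MA(v)$. Since $\omega_v\leq\tau\omega_{v/\tau}$, Demailly's inequality gives $\MA(v)\leq\tau^n\MA(u)$. From $\delta(v,u)\geq0$ we get
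$$
E(v)-E(u)\geq\int_X(v-u)\MA(v)=(\tau-1)\int_Xu\,\MA(v)\geq(\tau-1)\tau^n\int_Xu\,\MA(u).
$$
In general take negative $u_j\in\cH$ decreasing to $u$. The functions $P_\omega(\tau u_j)$ decrease, and $\int u_j\MA(u_j)=E(u_j)-J_\omega(u_j)$ tends to $\int u\,\MA(u)$. So $v=\lim_jP_\omega(\tau u_j)$ has the required properties.
\end{proof}

\begin{prop}\label{prop:lower}
For every $u\in\cE^1$, $\liminf_k(\Lambda_k(ku)-kE(u))\geq\cF_\gamma(u)$.
\end{prop}

\begin{proof}
We may assume $\sup u<0$. Let $m<\cF_{\alpha_-}(u)=\cF_\gamma(u)+cJ_\omega(u)$, and take $\chi,\psi$ from Proposition \ref{prop:anchor}. Let $v_k$ be given by Lemma \ref{lem:contact} with $\tau=k/k_-$. Then $k_-v_k\leq ku$, $d_1(v_k,u)=E(u)-E(v_k)\to0$, and
$$
k_-E(v_k)\geq k_-E(u)+c\int_Xu\,\MA(u)-o(1)=kE(u)-cJ_\omega(u)-o(1).
$$
Since $J_\chi(v_k)\to J_\chi(u)$, Lemma \ref{lem:inner} yields
$$
\Lambda_k(ku)\geq\Lambda_k(k_-v_k)\geq kE(u)-cJ_\omega(u)+m-o(1).
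$$
Now let $m$ increase to $\cF_{\alpha_-}(u)$.
\end{proof}

\subsection{Approximation by a larger class}
For an inner product $H$ on $H^0(X,kL+F)$ with orthonormal basis $(s_i)$, put
$$
\Lambda(H):=-\frac1N\log\frac{\det H}{\det H_k(0)},\qquad f_H:=\frac1{k_+}\log\Big(\frac1N\sum_i|s_i|^2\Big).
$$
Since $k_+\omega_{f_H}\geq\alpha_+$, we have $f_H\in\cH$.

\begin{lemma}\label{lem:outer}
Let $\chi\geq0$ and let $\psi\in\cH$ be a critical point of $\cF_{\alpha_++\chi}$. There is $C$ such that for all large $k$ and all $H$,
$$
k_+E(f_H)-\Lambda(H)+J_\chi(f_H)\geq\cF_{\alpha_++\chi}(\psi)-\frac Ck-\frac C{k^2N}\sum_i|a_i|,
$$
where the $e^{-a_i}$ are the eigenvalues of $H$ with respect to $H_k(k_+\psi)$.
\end{lemma}

\begin{proof}
Let $(s_i)$ be an $H_k(k_+\psi)$-orthonormal eigenbasis. Let $H^t$ be the inner product with orthonormal basis $(e^{ta_i/2}s_i)$, so that $H^1=H$. Write $f_t=f_{H^t}$, and let $g(t)$ be the left-hand side at $H^t$. The path $(f_t)$ is a subgeodesic and $\Lambda(H^t)$ is affine with slope $N^{-1}\sum a_i$. Hence
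$$
g(t)=(k_+-\bar\chi)E(f_t)+E_\chi(f_t)-\Lambda(H^t)
$$
is convex once $k_+\geq\bar\chi$.

Put $\beta=\beta_k(k_+\psi)$. By \eqref{eq:berg},
$$
f_0=\psi+k_+^{-1}\log(\beta/\mu_0)=\psi+k_+^{-1}\log(\omega_\psi^n/\omega^n)+O(k^{-2})\quad\text{in }C^2.
$$
Thus $k_+E(f_0)=k_+E(\psi)+\Ent(\psi)+O(k^{-1})$, and \eqref{eq:smooth} gives
$$
g(0)=\Ent(\psi)-\cF_{\gamma-c\omega}(\psi)+J_\chi(\psi)+O(k^{-1})=\cF_{\alpha_++\chi}(\psi)+O(k^{-1}).
$$
The functions $q_i=|s_i|^2/\sum_j|s_j|^2$ satisfy $\int q_i\,d\beta=1/N$. Therefore
$$
g'(0)=\sum_ia_i\int_Xq_i\,d\nu,\qquad\nu:=\MA(f_0)+k_+^{-1}J'_\chi(f_0)-\beta.
$$
We have $\MA(f_0)=\MA(\psi)+k^{-1}J'_{\Ric(\omega)-\Ric(\omega_\psi)}(\psi)+O(k^{-2})$. Together with \eqref{eq:berg} this gives
$$
\nu=k^{-1}J'_{\alpha_++\chi-\frac12\Ric(\omega_\psi)}(\psi)+O(k^{-2})=O(k^{-2}).
$$
So $|\nu|\leq Ck^{-2}\beta$ and $|g'(0)|\leq Ck^{-2}N^{-1}\sum|a_i|$. We conclude by convexity.
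\end{proof}

\begin{prop}\label{prop:upper}
In the setting of Theorem \ref{thm:gram}, assume $\Ent(u)<+\infty$ and write $\mu=\MA(u)$. Then
$$
\limsup_k\Big(\Lambda_k(k\phi+w)-kE(u)+\Ent\big(\mu\,|\,\beta_k(k\phi+w)\big)\Big)\leq\cF_\gamma(u)+\int_Xw\,d\mu.
$$
\end{prop}

\begin{proof}
Put $H=H_k(k\phi+w)$, which is finite because $\phi\geq u$ a.e. Let $m<\cF_{\alpha_+}(u)$, and take $\chi,\psi$ from Proposition \ref{prop:anchor}.

\smallskip
\noindent\textbf{Step 1: The eigenvalues of $H$.}
Since $\mu\ll\mu_0$, the set $K=\{\phi=u\}$ has positive volume, and $\phi\leq\sup u$ on $K$. For a section $s$ with $\sup|s|=1$, the function $k_+^{-1}\log|s|^2$ is $\omega$-psh with supremum $0$, hence uniformly bounded in $L^1$. Jensen's inequality on $K$ gives $H(s)\geq e^{-Ck}$. So $H$ is positive definite and, in the notation of Lemma \ref{lem:outer}, $a_i\leq Ck$. By Proposition \ref{prop:lower},
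\begin{equation}\label{eq:crude}
\Lambda(H)\geq\Lambda_k(ku)-\sup|w|\geq kE(u)-C.
\end{equation}
Hence $N^{-1}\sum a_i=\Lambda(H)-\Lambda_k(k_+\psi)\geq-Ck$, and $N^{-1}\sum|a_i|\leq Ck$. With $f_k=f_H$, Lemma \ref{lem:outer} now reads
\begin{equation}\label{eq:chow}
\Lambda(H)\leq k_+E(f_k)+J_\chi(f_k)-J_\chi(u)-m+O(k^{-1}).
\end{equation}

\smallskip
\noindent\textbf{Step 2: An identity on the contact set.}
The measure $\beta=\beta_k(k\phi+w)$ has density $e^{k_+f_k-k\phi-w}$, and $\phi=u$ holds $\mu$-a.e. Thus
$$
\Ent(\mu|\beta)=\Ent(u)-\int_X(k_+f_k-ku-w)\,d\mu.
$$
Adding the definition of $k_+\delta(u,f_k)$, we find
$$
k_+E(f_k)+\Ent(\mu|\beta)+k_+\delta(u,f_k)=kE(u)+B,\qquad B:=\Ent(u)+cJ_\omega(u)+\int_Xw\,d\mu.
$$
By \eqref{eq:chow},
\begin{equation}\label{eq:key}
\Lambda(H)-kE(u)+\Ent(\mu|\beta)+k_+\delta(u,f_k)\leq B-m+J_\chi(f_k)-J_\chi(u)+O(k^{-1}).
\end{equation}

\smallskip
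\noindent\textbf{Step 3: Passing to the limit.}
By (E2) and (E3), $J_\chi(f_k)\leq C(1+\delta(u,f_k))$. So \eqref{eq:crude} and \eqref{eq:key} force $\delta(u,f_k)=O(k^{-1})$, whence $J_\chi(f_k)\to J_\chi(u)$. The $\limsup$ in the statement is therefore at most $B-m$. Finally, $B-\cF_{\alpha_+}(u)=\cF_\gamma(u)+\int w\,d\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gram}]
Since $\Lambda_k(k\phi+w)\geq\Lambda_k(ku)-\sup|w|$, Proposition \ref{prop:lower} settles the case $\Ent(u)=+\infty$. Assume $\Ent(u)<+\infty$ and put $\mu=\MA(u)$. By Proposition \ref{prop:upper}, both assertions follow from
\begin{equation}\label{eq:need}
\liminf_k\big(\Lambda_k(ku+w)-kE(u)\big)\geq\cF_\gamma(u)+\int_Xw\,d\mu.
\end{equation}
For $w=0$ this is Proposition \ref{prop:lower}, so the theorem holds in that case, for any metric on $F$.

A smooth $w$ can be absorbed in the metric of $F$. This replaces $\gamma$ by $\gamma+dd^cw$, and $\Lambda_k(\cdot)$ by $\Lambda_k(\cdot+w)-\Lambda_k(w)$. By concavity $\int w\,d\beta_k(w)\leq\Lambda_k(w)\leq\int w\,d\beta_k(0)$, and both Bergman measures tend to $\mu_0$. So $\Lambda_k(w)\to\int w\,d\mu_0$, and \eqref{eq:J} gives the theorem for smooth $w$.

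Let $w$ be bounded and $w'$ smooth. The arithmetic-geometric mean inequality for the eigenvalues of $H_k(ku+w)$ relative to $H_k(ku+w')$ gives
$$
\Lambda_k(ku+w')-\Lambda_k(ku+w)\leq\log\int_Xe^{w'-w}\,d\beta_k(ku+w')\longrightarrow\log\int_Xe^{w'-w}\,d\mu,
$$
by the convergence in total variation just proved. Letting $w'\to w$ boundedly and almost everywhere yields \eqref{eq:need}.
\end{proof}

\section{Fujita approximation and Bergman measures}

From now on $L$ is big. By Fujita's theorem \cite{Fuj94}, $N_k\sim Vk^n/n!$, and there are decompositions $\pi^*L=A+D$ with $A^n$ arbitrarily close to $V$. Here $\pi:Y\to X$ is a smooth projective modification, $A$ is an ample $\mathbb Q$-line bundle and $D$ is an effective $\mathbb Q$-divisor.

\begin{proof}[Proof of Theorem \ref{thm:big}(i)]
Fix such a decomposition, and omit $\pi^*$ for functions and measures. Choose $r\geq1$ with $rD$ integral, and a metric on $rA$ of curvature $r\eta>0$. Together with $h$ it induces a metric on $\mathcal O(rD)$. If $s_D$ is the canonical section, $g=r^{-1}\log|s_D|^2$ satisfies $\pi^*\theta+dd^cg=\eta+[D]$. Put $\mu_Y=\eta^n/A^n$ and $\mu_0=e^{\ell}\mu_Y$; the function $\ell$ is bounded above.

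\smallskip
\noindent\textbf{Step 1: Projection of the potential.}
Following \cite{DTT24}, let $v$ be the largest $\eta$-psh function with $v+g\leq u$. As $u$ has minimal singularities, some constant is a candidate, so $v$ is bounded. Every $\pi^*\theta$-psh function below $g+C$ is the sum of $g$ and an $\eta$-psh function. Hence $v+g=P_{\pi^*\theta}(\min(g+C,u))$ for $C>\sup v$, and \eqref{eq:roof} gives
\begin{equation}\label{eq:proj}
\eta_v^n\leq V\,\mathbf1_{\{v+g=u\}}\MA(u).
\end{equation}
Since $\ell$ is bounded above, $v$ has finite entropy with respect to $\mu_Y$.

\smallskip
\noindent\textbf{Step 2: Comparison of Bergman measures.}
Fix $0\leq j<r$, let $k=rm+j$, and put $F=j\pi^*L-rD$. Multiplication by $s_D^{m+1}$ embeds $H^0(Y,mrA+F)$ in $H^0(X,kL)$. The form $H_k(k\phi)$ restricts to $\int_Y|\cdot|^2e^{-W_m}d\mu_Y$, where
$$
W_m=k\phi-(m+1)rg-\ell.
$$
For $T>0$ put $w=\min(T,ju-rg-\ell)$, defined almost everywhere. It is bounded, because $ju-rg\geq jv-(r-j)g$. We have $W_m\geq mrv+w$ a.e., with equality on $\Omega_T=\{\phi=u=v+g,\ w<T\}$.

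Let $N'_m=h^0(Y,mrA+F)$, and let $\beta'_m$ be the Bergman measure on $Y$ of the weight $mrv+w$. The density of $N_k\beta_k(k\phi)$ is the supremum of $|s|^2e^{-k\phi}$ over sections of norm one, and likewise on $Y$. Therefore
$$
N_k\,\beta_k(k\phi)\geq N'_m\,\mathbf1_{\Omega_T}\beta'_m.
$$
By Theorem \ref{thm:gram} on $(Y,rA)$, the right-hand side divided by $N_k$ converges in total variation to $V^{-1}\mathbf1_{\Omega_T}\eta_v^n$. By \eqref{eq:proj} this measure is at most $\MA(u)$, and its mass tends to $A^n/V$ as $T\to\infty$. Doing this for each $j$, we get
$$
\limsup_k\|\beta_k(k\phi)-\MA(u)\|\leq2(1-A^n/V),
$$
which is as small as we wish.
\end{proof}

\section{Fekete determinants}

In this section $\phi\in C^{1,1}(X)$, $u=P_\theta(\phi)$ and $b\in(0,\infty]$ are fixed. By \cite{Ber18,DT21},
\begin{equation}\label{eq:eq}
\mu:=\MA(u)=V^{-1}\mathbf1_{\{u=\phi\}}\theta_\phi^n=\rho\mu_0,
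\end{equation}
and $\theta_\phi\geq0$ a.e. on $\{u=\phi\}$. In particular $\rho$ is bounded. By Theorem \ref{thm:big}(i), $\rho_k:=\beta_k(k\phi)/\mu_0$ tends to $\rho$ in $L^1$.

\subsection{Coherent states}
Give $H^0(X,kL)$ the inner product $H_k(k\phi)$. Define $e_x$, up to a phase, by $\langle s,e_x\rangle=N^{-1/2}s(x)$, where $s(x)$ is read in a unit frame for $(he^{-\phi})^k$. Then
\begin{equation}\label{eq:frame}
\|e_x\|^2=\rho_k(x),\qquad N\int_X|\langle s,e_x\rangle|^2d\mu_0(x)=\|s\|^2.
\end{equation}
For a finite family of points $S$, let $G_S$ be the Gram matrix of $(e_x)_{x\in S}$ and $\Delta(S)=\det G_S$, with $\Delta(\emptyset)=1$. Adding a point $x$ multiplies $\Delta(S)$ by the squared distance from $e_x$ to the span of the previous vectors. Hence $\Delta(S\sqcup S')\leq\Delta(S)\Delta(S')$. For $|S|=N$, the function in Theorem \ref{thm:big}(ii) is $D_k=N^N\Delta$.

Fix a Riemannian distance $d$ on $X$ and put $\vep=k^{-1/2}$. Near each $x$ there is a holomorphic frame of $L$ in which the weight of $he^{-\phi}$ is $O(d(x,\cdot)^2)$, uniformly in $x$. The mean value and Cauchy inequalities at scale $\vep$ give
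\begin{equation}\label{eq:local}
|\langle s,e_x\rangle|^2\leq CN\int_{B(x,\vep)}|\langle s,e_y\rangle|^2d\mu_0(y),\qquad\rho_k\leq C,\qquad\dist(e_y,\C e_x)\leq C\frac{d(x,y)}\vep.
\end{equation}
The local model is the family of unit vectors $(\hat e_\zeta)_{\zeta\in\C^n}$ in Fock space with
$$
\langle\hat e_\xi,\hat e_\zeta\rangle=\exp\big(\pi\zeta\cdot\bar\xi-\tfrac\pi2|\zeta|^2-\tfrac\pi2|\xi|^2\big).
$$
The next lemma is a form of Berman's bulk universality \cite{Ber18}.

\begin{lemma}\label{lem:scale}
Every sequence $k\to\infty$ has a subsequence with the following properties.
\begin{itemize}
\item[(i)] For a.e.\ $x$, in a fixed finite atlas and with suitable phases, $\langle e_{x+\vep\xi},e_{x+\vep\zeta}\rangle$ converges locally uniformly on $\C^n\times\C^n$. The limit is $0$ if $\rho(x)=0$. Otherwise it is $\rho(x)\langle\hat e_{T_x\xi},\hat e_{T_x\zeta}\rangle$ for some $T_x\in GL_n(\C)$, and $N\mu_0$ converges in the variable $T_x\zeta$ to $\rho(x)^{-1}$ times Lebesgue measure.
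\item[(ii)] $\lim_{r\to\infty}\limsup_kt_k(r)=0$, where $t_k(r):=N\iint_{d(x,y)>r\vep}|\langle e_x,e_y\rangle|^2d\mu_0\,d\mu_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We know that $\rho_k\to\rho$ in $L^1$, and translations are continuous in $L^1$. So, along a subsequence and for a.e.\ $x$, the function $\rho_k(x+\vep\,\cdot)$ tends to the constant $\rho(x)$ in $L^1$ of the unit ball. Take such an $x$ at which $\phi$ has a second order Taylor expansion. In a suitable frame the rescaled weights $q_k$ of $(he^{-\phi})^k$ converge locally uniformly to the Hermitian form $q$ with $dd^cq=\theta_\phi(x)$. We can write
$$
\langle e_{x+\vep\xi},e_{x+\vep\zeta}\rangle=K_k(\zeta,\xi)\,e^{-(q_k(\zeta)+q_k(\xi))/2},
$$
where $K_k$ is holomorphic in $(\zeta,\bar\xi)$ and locally uniformly bounded by \eqref{eq:local}. Any limit of $K_k$ equals $\rho(x)e^{q(\zeta)}$ on the diagonal near $0$, so it equals $\rho(x)e^{q(\zeta,\xi)}$ everywhere. For a.e.\ $x$ with $\rho(x)>0$, \eqref{eq:eq} shows that $q=\pi|T_x\cdot|^2$ is positive definite and that $V\rho\mu_0=(dd^cq)^n$ at $x$. Since $N\sim Vk^n/n!$, this proves (i).

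By \eqref{eq:frame}, $1-t_k(r)$ is the corresponding integral over $d(x,y)\leq r\vep$. Now (ii) follows from (i), Fatou's lemma, $\int_{\C^n}e^{-\pi|\zeta|^2}=1$ and $\int\rho\,d\mu_0=1$.
\end{proof}

\subsection{The thermodynamic limit}
As is usual in statistical mechanics, we let the number of points vary. For a compact set $Q\subset X$ and $\lambda\in\R$, put
$$
\Pi_k(Q,\lambda):=\begin{cases}\displaystyle\max_{S\subset Q}\big(\log\Delta(S)+\lambda|S|\big),&b=\infty,\\[2mm]
\displaystyle\frac1b\log\sum_{m\geq0}\frac{N^m}{m!}\int_{Q^m}(e^{\lambda m}\Delta)^b\,d\mu_0^{\otimes m},&b<\infty.\end{cases}
$$
This is nonnegative, increasing and subadditive in $Q$, and increasing and convex in $\lambda$.

In a maximizing $S$ for $b=\infty$, each $e_x$ is at distance at least $e^{-\lambda/2}$ from the span of the others, since otherwise we would gain by deleting $x$. By \eqref{eq:local}, $S$ is then $c_\lambda\vep$-separated. Since $\Delta(S)\leq C^{|S|}$, we get for every $b$
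\begin{equation}\label{eq:bound}
\Pi_k(Q,\lambda)\leq C_\lambda N\mu_0\big(\{d(\cdot,Q)\leq\vep\}\big).
\end{equation}

Define $\hat\Pi(Q,\lambda)$ for compact $Q\subset\C^n$ in the same way, using the vectors $\hat e_\zeta$, and Lebesgue measure in place of $N\mu_0$. It is finite by the same arguments, and invariant under translations. For parallelepipeds $P,P'$, covering $RP$ by translates of $P'$ shows that $\limsup_{R\to\infty}\hat\Pi(RP,\lambda)/|RP|\leq\hat\Pi(P',\lambda)/|P'|$. Hence
$$
p(\lambda):=\lim_{R\to\infty}\hat\Pi(RP,\lambda)/|RP|
$$
exists and depends only on $n,b,\lambda$.

\begin{prop}\label{prop:pressure}
For every $\lambda\in\R$,
$$
\lim_{k\to\infty}\frac1N\Pi_k(X,\lambda)=\cP(\lambda):=\int_Xp\Big(\lambda+\Big(1-\frac1b\Big)\log\rho\Big)\,d\mu.
$$
\end{prop}

\begin{proof}
It suffices to argue along a subsequence as in Lemma \ref{lem:scale}. Cut $X$ into finitely many pieces with piecewise smooth boundary, each relatively compact in a chart. For $R\geq1$, a \emph{cell} is a closed cube of the coordinate grid of mesh $R\vep$ contained in the interior of a piece. Put
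$$
\Sigma_k(R):=N^{-1}\sum_{Q\text{ cell}}\Pi_k(Q,\lambda).
$$

\smallskip
\noindent\textbf{Step 1: The sum over the cells.}
The number $\Sigma_k(R)$ is the $\mu_0$-integral of the function equal to $\Pi_k(Q,\lambda)/(N\mu_0(Q))$ on each cell $Q$. By \eqref{eq:bound}, this function is bounded independently of $k$ and $R$. At a.e.\ $x$ it tends to $0$ if $\rho(x)=0$, and otherwise to
$$
\rho(x)\,|RP_x|^{-1}\,\hat\Pi\big(RP_x,\lambda+(1-1/b)\log\rho(x)\big),\qquad P_x:=T_x[0,1]^{2n}.
$$
Indeed, the rescaled cell containing $x$ is a bounded translate of $[0,R]^{2n}$, so Lemma \ref{lem:scale}(i) and the translation invariance of $\hat\Pi$ apply. For $b=\infty$ the maximizers have bounded cardinality, and for $b<\infty$ the series is dominated by an exponential series.

Dominated convergence gives $\lim_R\lim_k\Sigma_k(R)=\cP(\lambda)$. In particular $\cP$ is finite and convex, hence continuous. By \eqref{eq:bound} the complement of the cells contributes $o(N)$. Subadditivity therefore gives $\limsup_kN^{-1}\Pi_k(X,\lambda)\leq\cP(\lambda)$.

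\smallskip
\noindent\textbf{Step 2: Interaction between cells.}
If $b=\infty$, let $S_Q$ be a maximizer in the cell $Q$. If $b<\infty$, choose the $S_Q$ at random and independently, with law proportional to the integrand defining $\Pi_k(Q,\lambda)$. Let $S$ be their disjoint union, and let $G^0_S$ be the block diagonal matrix with blocks $G_{S_Q}$. Write $\mathbb E$ for the expectation, to be ignored if $b=\infty$. We claim that
\begin{equation}\label{eq:HS}
\mathbb E|S|\leq C_\lambda N,\qquad\mathbb E\|G_S-G_S^0\|_{HS}^2\leq N\big(C_\lambda t_k(r)+C_{\lambda,r}/R\big).
\end{equation}

For $b=\infty$, each ball of radius $\vep$ contains at most $C_\lambda$ points of $S$. Applying \eqref{eq:local} in both variables, we see that pairs at distance more than $(r+2)\vep$ contribute at most $C_\lambda Nt_k(r)$. The other pairs from different cells lie within $(r+2)\vep$ of the boundary of a cell. There are at most $C_{\lambda,r}N/R$ of them, and each contributes a bounded amount.

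For $b<\infty$, adding a point multiplies $\Delta$ by at most $C$, so the intensity of $S_Q$ is at most $C_\lambda N\mu_0$. By independence, the second expectation is at most $C_\lambda N^2\iint|\langle e_x,e_y\rangle|^2$, taken over pairs in different cells. Splitting at distance $r\vep$ gives \eqref{eq:HS}.

By the Cauchy--Schwarz inequality and Lemma \ref{lem:scale}(ii), the trace norm satisfies
\begin{equation}\label{eq:trace}
\lim_{R\to\infty}\limsup_k\,N^{-1}\,\mathbb E\|G_S-G_S^0\|_1=0.
\end{equation}

\smallskip
\noindent\textbf{Step 3: The lower bound.}
Let $\sigma>0$ be small, $\lambda'=\lambda+\sqrt\sigma$ and $z=\sqrt\sigma e^{\lambda'}<1$. Define $\Pi^\sigma_k$ like $\Pi_k(X,\lambda)$, with $\det(G_S+\sigma)$ in place of $\Delta(S)$. Differentiating along the segment from $G^0_S$ to $G_S$ gives
$$
\log\det(G_S+\sigma)\geq\log\det G_S^0-\sigma^{-1}\|G_S-G^0_S\|_1.
$$
Hence, using Jensen's inequality if $b<\infty$,
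\begin{equation}\label{eq:reg}
\Pi_k^\sigma\geq N\Sigma_k(R)-\sigma^{-1}\,\mathbb E\|G_S-G^0_S\|_1.
\end{equation}
On the other hand, for any family $S$ we have $\det(G_S+\sigma)=\sum_{T\subset S}\sigma^{|S|-|T|}\Delta(T)$, and $\sum_{T\subset S}\sigma^{(|S|-|T|)/2}\leq e^{\sqrt\sigma|S|}$. Thus
$$
e^{\lambda|S|}\det(G_S+\sigma)\leq\max_{T\subset S}z^{|S|-|T|}e^{\lambda'|T|}\Delta(T).
$$
For $b=\infty$ this gives $\Pi^\sigma_k\leq\Pi_k(X,\lambda')$. For $b<\infty$, raise it to the power $b$, bound the maximum by the sum, and integrate out the points of $S\setminus T$. This gives $\Pi_k^\sigma\leq\Pi_k(X,\lambda')+Nz^b/b$.

Combine these bounds with \eqref{eq:trace} and \eqref{eq:reg}, and let $k\to\infty$, $R\to\infty$, $\sigma\to0$ in this order. We obtain $\liminf_kN^{-1}\Pi_k(X,\lambda_1)\geq\cP(\lambda)$ whenever $\lambda_1>\lambda$. The continuity of $\cP$ finishes the proof.
\end{proof}

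\subsection{Configurations with exactly $N$ points}

\begin{proof}[Proof of Theorem \ref{thm:big}(ii)]
For $b=\infty$ set $\Phi_k=N^{-1}\log\max_{|S|=N}\Delta(S)$. For $b<\infty$ set
$$
Z_m=\frac{N^m}{m!}\int_{X^m}\Delta^b\,d\mu_0^{\otimes m},\qquad\Phi_k=\frac1{bN}\log Z_N.
$$
By Stirling's formula, $N^{-1}\log\|D_k\|_{L^b}=\log N+\Phi_k-1/b+o(1)$. With $\kappa=\min(b,1)$, we claim that for all $\lambda\in\R$,
\begin{equation}\label{eq:canon}
0\leq N^{-1}\Pi_k(X,\lambda)-\lambda-\Phi_k\leq Ce^{-\kappa\lambda}.
\end{equation}
The first inequality is clear, and $\Delta(S)=0$ when $|S|>N$. Suppose $|S|=N-j$ and $\Delta(S)>0$. By \eqref{eq:frame}, the squared distance from $e_x$ to the span of $(e_y)_{y\in S}$ has $\mu_0$-mean $j/N$, and it is at most $C$.

For $b=\infty$, adding points one at a time gives $\Delta(S)\leq e^{N\Phi_k}N^j/j!$. Since $(Ne^{-\lambda})^j/j!\leq\exp(Ne^{-\lambda})$, this proves \eqref{eq:canon}.

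For $b<\infty$, put $b'=\max(b,1)$. The $b$-th power of the squared distance has mean at least $C^{-1}(j/N)^{b'}$. Hence $Z_{N-j}\leq Z_NC^j(N^j/j!)^{b'}$, and \eqref{eq:canon} follows from
$$
\sum_j(Ce^{-b\lambda})^j(N^j/j!)^{b'}\leq\exp\big(b'N(Ce^{-b\lambda})^{1/b'}\big).
$$

Proposition \ref{prop:pressure} and \eqref{eq:canon} show that $\Phi_k$ converges to a real number $\Phi$, and that $0\leq\cP(\lambda)-\lambda-\Phi\leq Ce^{-\kappa\lambda}$ for all $\lambda$. Apply this first to $\mathbb P^n$ with the Fubini--Study data, where $\rho=1$. We obtain a constant $\Phi^0$, depending only on $n$ and $b$, with
$$
0\leq p(\lambda)-\lambda-\Phi^0\leq Ce^{-\kappa\lambda}\qquad(\lambda\in\R).
$$
Inserting this in the definition of $\cP$ gives, in general,
$$
\Big|\cP(\lambda)-\lambda-\Phi^0-\Big(1-\frac1b\Big)\Ent(u)\Big|\leq Ce^{-\kappa\lambda}\int_{\{\rho>0\}}\rho^{1-\kappa(1-1/b)}\,d\mu_0.
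$$
The exponent of $\rho$ is nonnegative, so the integral is finite. Letting $\lambda\to+\infty$ proves the statement, with $c(n,b)=\Phi^0-1/b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing from an $H_k(k\phi)$-orthonormal basis to an $H_k(0)$-orthonormal one multiplies $D_k$ by $e^{-N\Lambda_k(k\phi)}$. Theorem \ref{thm:gram} with $F$ trivial gives
$$
\Lambda_k(k\phi)=kE(u)+\tfrac12\cM(u)+J_{\Ric(\omega)}(u)+o(1)=kE(u)-\tfrac12\cM(u)+\Ent(u)+o(1).
$$
Subtracting this from the formula of Theorem \ref{thm:big}(ii) gives the result.
\end{proof}

\end{document}
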